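\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumerate}

\newtheorem*{thmA}{Theorem~A}
\newtheorem*{thmB}{Theorem~B}
\newtheorem*{thmC}{Theorem~C}
\newtheorem*{corC}{Corollary~C}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\def\al{\alpha}\def\be{\beta}\def\ga{\gamma}\def\Ga{\Gamma}
\def\de{\delta}\def\De{\Delta}\def\eps{\varepsilon}\def\ka{\kappa}
\def\la{\lambda}\def\La{\Lambda}\def\Om{\Omega}\def\th{\theta}
\def\ph{\varphi}\def\ze{\zeta}\def\pa{\partial}\def\ov{\overline}
\def\C{\mathbb C}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\Z{\mathbb Z}
\renewcommand{\SS}{\mathbb S}
\def\gO{\mathscr O}\def\gM{\mathscr M}\def\gB{\mathscr B}\def\gS{\mathscr S}
\def\Chol{\mathscr C^1_{\rm hol}}
\def\I{{\rm i}}\def\ee{{\rm e}}\def\dd{{\rm d}}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\Exp}{Exp}
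\DeclareMathOperator{\IM}{Im}\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\ID}{Id}
\newcommand{\tn}[1]{\textnormal{(#1)}}
\newcommand{\norm}[1]{\Vert#1\Vert}

\begin{document}

\begin{center}
{\LARGE\bf Hadamard quasianalyticity for monogenic\\[1ex]
solutions of small divisor problems}

\bigskip
{\small Claude. Autonomous unpublished manuscript}
\end{center}

\begin{abstract}
Remove from the Riemann sphere a neighbourhood of size $\ee^{-\psi(m)}$ of each
root of unity of order~$m$, where $\psi$ is a regular weight. We prove that the
monogenic functions on the remaining set are determined by their asymptotic
expansion at a Diophantine point of the unit circle if and only if
$\sum\psi(m)/m^2=\infty$. As a result, the solutions of the cohomological
equation, of the Siegel problem, and of the local conjugacy problems for circle
maps and standard maps belong to spaces which are quasianalytic in the sense of
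Hadamard at any given Bruno point.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Let $q=\ee^{2\pi\I\al}$ be the multiplier of a one-dimensional small divisor
problem, such as the linearization of a holomorphic germ or of a circle map. The
solution is holomorphic in~$q$ off the unit circle~$\SS$, and the roots of unity
obstruct analytic continuation across~$\SS$. It is nevertheless Whitney
differentiable, in the complex sense, on compact sets obtained by deleting a
small neighbourhood of each root of unity \cite{He,Ri,MS1,CM}; it is thus
monogenic in the sense of Borel \cite{Bo}. At a Diophantine point of~$\SS$ it has
a Taylor series, which in general diverges. Our subject is whether this series
determines the function. Herman \cite[III.16]{He} doubted it, even for the
linearized equation.

Borel's uniqueness theorem and its refinement by Winkler \cite{Wk} do not apply:
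for holes of radius $\ee^{-\psi(m)}$ about the roots of order~$m$ they need
$\psi$ to grow faster than~$m^2$, whereas small divisor problems allow only
linear growth. Marmi and Sauzin \cite{MS1} showed that, at quadratic
irrationals, the linear problem escapes all quasianalytic Carleman classes. They
also obtained a special uniqueness property for that problem at constant-type
points, from series whose poles lie on one side of the point. Garay and van
Straten \cite{GS} construct quasianalytic classes under geometric conditions on
the poles, and give flat functions on the usual Diophantine domains.

The general result available so far is that of Marmi and Sauzin \cite{MS2}:
these functions are determined by their restriction to any set of positive
length, or by their Taylor series at a point \emph{off}~$\SS$. It is the
uniqueness principle used for KAM curves and Mather's minimal action in
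\cite{CMS,CMSS,FKT}. Fierobe, Kaloshin and Trujillo \cite{FKT} ask whether the
minimal action is determined by its jet at a single rotation number; see also
\cite{Hel}.

In Part~A we prove a criterion of Denjoy--Carleman type: quasianalyticity at a
Diophantine point holds exactly when $\sum\psi(m)/m^2$ diverges (Theorem~A).
Part~B draws the consequences (Theorems~B and~C):
\begin{enumerate}[--]
\item The monogenic space of the Siegel problem is quasianalytic at
\emph{every} point of its domain. Every infinite subset of one of its defining
compact sets is a uniqueness set.
\item The monogenic space of the linear problem is quasianalytic at every Bruno
point, but not at every point of its domain.
\item For circle maps, the space used in \cite{He,MS2} is quasianalytic at no
point of~$\SS$, but the solution lies in a smaller space which is. The same
argument answers the question of \cite{FKT} on the Diophantine set, for analytic
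standard maps in the KAM regime.
\end{enumerate}
Convergence of $\sum\psi(m)/m^2$ is the Bruno--R\"ussmann condition on the
function~$\ee^\psi$, so Theorem~A seems at first to exclude such applications.
They are possible because the very good rational approximations of a given
number are extremely sparse: the Bruno series still converges uniformly when
$\psi(m)$ is about $m/\log m$.

Cancelling finitely many poles and then estimating harmonic measure is a device
from the theory of rapid rational approximation, which goes back to Beurling
\cite{Be}. Harmonic measure on discs with holes was used in KAM theory by
Krikorian \cite{Kr}. Our flat functions come from canonical products, as is
classical in the moment problem (see \cite{BS}, and \cite{GS}). The Newton steps
of Section~\ref{secKAM} are of Moser's type, the second being that of Levi and
Moser \cite{LM}. For those problems under the Bruno condition, see \cite{Ri,BG}.

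\bigskip
\begin{center}{\Large\bf Part A: A criterion for quasianalyticity}\end{center}

\section{Multiplier domains and asymptotic expansions}

We follow the notation of \cite{MS2}. For a closed set $A\subset\R$ with bounded
gaps (components of $\R\setminus A$), let
\[ A^\C=\{x+\I y \mid |y|\ge\dist(x,A)\}. \]
Its complement is the union of the open squares~$\De_J$ whose diagonals are the
gaps~$J$. If $\al\in A^\C$ and $\al_*$ is a point of~$A$ nearest to $\RE\al$, then
\begin{equation}\label{eqstar}
|\al-\la|\ge\tfrac12|\al_*-\la|,\qquad \la\in\R.
\end{equation}
If $A$ is $\Z$-invariant, we put $K(A)=\Exp(A^\C)\cup\{0,\infty\}$, where
$\Exp(\al)=\ee^{2\pi\I\al}$. Our sets~$A$ contain no rational, so $K(A)$ is the
closure of its interior, which has one component on each side of~$\SS$.

For a complex Banach space~$B$, $\gO(K,B)$ is the space of continuous functions
$K\to B$ which are holomorphic in the interior of~$K$. Its subspace $\Chol(K,B)$
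consists of those which are $\mathscr C^1$ in the complex Whitney sense.

We write $m(\la)$ for the denominator of $\la\in\Q$, and $m(\La)$ for the order
of a root of unity~$\La$. Throughout, $\al_0$ is irrational, $q_0=\Exp(\al_0)$,
the convergents of~$\al_0$ are $\la_k=n_k/m_k$ (see Appendix~\ref{appCF}), and
$d_\la=|\la-\al_0|$.

\begin{Def}
A space of functions is \emph{quasianalytic at $q_0\in\SS$} if each of its
elements has an asymptotic expansion $\sum a_n(q-q_0)^n$ as $q\to q_0$ radially,
the same from both sides, and only the zero function has zero expansion.
\end{Def}

Radial approach makes the uniqueness statements as strong as possible. Our
counterexamples will be flat for unrestricted approach within~$K$.

\begin{Def}
A \emph{weight} is a function $\psi\colon[1,\infty)\to(0,\infty)$ such that
$\psi(t)/t$ is non-increasing and $\psi(t)/\sqrt t$ is non-decreasing.
\end{Def}

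Given positive radii $\rho=(\rho_\la)_{\la\in\Q}$, we set
\[ A(\rho)=\R\setminus\bigcup_\la(\la-\rho_\la,\la+\rho_\la),\qquad
\ell_\la=\log(1/\rho_\la). \]
The next two lemmas are proved in Appendix~\ref{appLem}.

\begin{lemma}\label{lemGap}
For each weight $\psi$ there is $\ga_0\in(0,1/8)$ such that, if
$\rho_\la\le\ga_0\ee^{-\psi(m(\la))}$ for all~$\la$, then each gap~$J$
of~$A(\rho)$ contains a rational~$\la$ with
$J\subset[\la-2\rho_\la,\la+2\rho_\la]$.
\end{lemma}

We choose one such~$\la$ and call it the \emph{label} of~$J$. Then $\ov\De_J$ lies
within distance $2\rho_\la$ of~$\la$, and $\pa\De_J$ has length at most $12\rho_\la$.

\begin{lemma}\label{lemFarey}
If an interval~$I$ contains at least two rationals with denominator $\le M$, then
$\sum_{\la\in I,\,m(\la)\le M}1/m(\la)\le 2M|I|$.
\end{lemma}

\begin{Def}
The family $\rho$ is \emph{adapted} to $(\psi,\al_0)$ if
\[ \rho_\la\le\min\bigl(\ga_0\ee^{-\psi(m(\la))},\,d_\la/4\bigr)
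\ \text{ for all }\la,\qquad
\sum_k\frac{\log m_{k+1}}{\ell_{\la_k}}<\infty. \]
\end{Def}

Suppose $\rho$ adapted and let $A=A(\rho)$. By \eqref{eqCF},
$\log(1/d_\la)\le o(\ell_\la)$ as $m(\la)\to\infty$. Since also
$\sum_m m\,\ee^{-\psi(m)/4}<\infty$, we have for every~$N$
\begin{equation}\label{eqsmall}
\sum_{d_\la\le2}\rho_\la^{1/2}d_\la^{-N}<\infty,\qquad\text{hence}\qquad
\sum_{d_\la\le r}\rho_\la^{1/2}=O(r^N)\quad(r\to0).
\end{equation}

An open disc~$D$ is \emph{based on}~$A$ if it has a real diameter $(a,b)$ with
$a,b\in A$ which meets~$A$. Let $\Ga_D=\pa D-\sum_{J\subset(a,b)}\pa\De_J$. For
$F\in\gO(\ov D\cap A^\C,B)$ and $z\in D$ with $|\IM z|>\dist(\RE z,A)$,
\begin{equation}\label{eqCauchy}
F(z)=\frac1{2\pi\I}\int_{\Ga_D}\frac{F(\ze)}{\ze-z}\,\dd\ze.
\end{equation}
To see this, add Cauchy's formulas for the two rectifiable Jordan domains
$\{\ze\in D\mid\pm\IM\ze>\dist(\RE\ze,A)\}$; the integrals over~$A$ cancel.

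In the next lemma and in Section~\ref{secUniq} we use the coordinate
$z=\al-\al_0$, translate all sets accordingly, and write $z_\la=\la-\al_0$.

\begin{lemma}\label{lemExp}
Let $D\ni0$ be based on~$A$, let $f\in\gO(\ov D\cap A^\C,B)$, and put
$a_n=\frac1{2\pi\I}\int_{\Ga_D}f(\ze)\ze^{-n-1}\dd\ze$. If
$|z|\le\frac12\dist(0,\pa D)$ and $|z-z_\la|\ge4\rho_\la$ for all~$\la$, then
\[
\Bigl\Vert f(z)-\sum_{n<N}a_nz^n\Bigr\Vert\le
C_{N,D}\,|z|^N\max\norm f\,
\Bigl(1+\sum_{z_\la\in D}\frac{\rho_\la}{d_\la^N|z-z_\la|}\Bigr).
\]
In particular $\sum a_nz^n$ is the asymptotic expansion of~$f$ along $\I\R$, so
the $a_n$ do not depend on~$D$ or~$\rho$.
\end{lemma}

\begin{proof}
For non-real $z$, \eqref{eqCauchy} shows that the remainder is
$\frac{z^N}{2\pi\I}\int_{\Ga_D}\frac{f(\ze)\,\dd\ze}{\ze^N(\ze-z)}$. On the square
labelled~$\la$ we have $|\ze|\ge d_\la/2$ and $|\ze-z|\ge|z-z_\la|/2$, whence the
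bound. Real points are reached as vertical limits. On $\I\R$ we have
$|z-z_\la|\ge d_\la$, and \eqref{eqsmall} applies.
\end{proof}

\section{The criterion}\label{secCrit}

Let $K_{\psi,\ga}=K(A(\rho))$ with $\rho_\la=\ga\,\ee^{-\psi(m(\la))}$. Let
$\gS_\psi$ be the space of series
\begin{equation}\label{eqBWD}
f(q)=\sum_\La\frac{c_\La}{q-\La}
\end{equation}
over the roots of unity, with $c_\La=O(\ee^{-\psi(m(\La))})$.

\begin{thmA}
Let $\psi$ be a weight and $\al_0$ a Diophantine number. For all small enough
$\ga>0$ the following are equivalent:
\begin{enumerate}[(i)]
\item $\sum_m\psi(m)/m^2=\infty$;
\item $\gO(K_{\psi,\ga},B)$ is quasianalytic at~$q_0$ for every~$B$;
\item $\Chol(K_{\psi,\ga},\C)$ is quasianalytic at~$q_0$;
\item $\gS_\psi$ is quasianalytic at~$q_0$.
\end{enumerate}
Moreover, (i) implies the other statements for every irrational $\al_0$ with
$\sum_k\log m_{k+1}/\psi(m_k)<\infty$.
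\end{thmA}

The two directions rest on the following propositions.

\begin{prop}\label{propU}
Let $\psi$ be a weight with $\sum\psi(m)/m^2=\infty$, let $\rho$ be adapted to
$(\psi,\al_0)$, and let $D\ni\al_0$ be based on $A=A(\rho)$. If
$f\in\gO(\ov D\cap A^\C,B)$ has zero expansion at~$\al_0$, then $f\equiv0$.
\end{prop}

\begin{prop}\label{propF}
Let $\psi$ be a weight with $\sum\psi(m)/m^2<\infty$ and let $\al_0$ be
Diophantine. There are $c_\La=O(\ee^{-\psi(m(\La))})$, not all zero, such that
\begin{equation}\label{eqmom}
\sum_\La c_\La(\La-q_0)^{-n}=0\qquad\text{for all } n\ge0.
\end{equation}
\end{prop}

\begin{rem}\label{remBWD}
We shall use three facts about a series \eqref{eqBWD} with $\sum|c_\La|<\infty$.
First, $c_\La$ is the radial limit of $(q-\La)f(q)$ at~$\La$, so $f\not\equiv0$
unless all $c_\La$ vanish. Second, the series converges normally in $\Chol(K,\C)$
if $\sum|c_\La|\dist(\La,K)^{-2}<\infty$. Third, if \eqref{eqmom} holds with
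absolute convergence, then for every~$N$
\[ f(q)=(q-q_0)^N\sum c_\La(\La-q_0)^{-N}(q-\La)^{-1}. \]
\end{rem}

\begin{proof}[Proof of Theorem~A]
The condition $\sum\log m_{k+1}/\psi(m_k)<\infty$ holds for Diophantine~$\al_0$.
By \eqref{eqCF} it makes $\ga\,\ee^{-\psi(m(\la))}$ an adapted family for
small~$\ga$. Lemma~\ref{lemExp}, Proposition~\ref{propU} and analytic
continuation on each side of~$\SS$ give (i)$\Rightarrow$(ii), and (ii)
implies~(iii). By \eqref{eqstar},
$\dist(\La,K_{\psi,\ga})\ge c\,\ee^{-\psi(m(\La))}$, so
$\gS_{3\psi}\subset\Chol(K_{\psi,\ga},\C)$. Applied to $\psi/3$, this gives
(i)$\Rightarrow$(iv). If (i) fails, Proposition~\ref{propF} for $3\psi$ and
Remark~\ref{remBWD} give a non-zero $f\in\gS_{3\psi}$ which is $O(|q-q_0|^N)$
on~$K_{\psi,\ga}$ for all~$N$. Thus (iii) and (iv) fail.
\end{proof}

\section{Proof of Proposition~\ref{propU}}\label{secUniq}

Composing with linear forms, we may assume $B=\C$ and $|f|\le1$. The weight now
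enters only through $\ell_\la\ge\psi(m(\la))$, so we may multiply it by a small
constant and assume $\psi(t)\le t$. The letters $c,C$ denote positive constants
independent of the small parameters $r,x,y$. By \eqref{eqsmall}, the gaps meeting
$[-r,r]$ have total length $O(r^N)$ for every~$N$.

For small $y>0$, define $M(y)$ and $L(y)$ by
\[ L(y)=\psi(M(y))=y\,M(y)^2. \]
Both tend monotonically to~$\infty$ as $y\downarrow0$, and $M(y)\le1/y$. For
$C\ge1$, the inequality $\psi(M/C)\ge\psi(M)/C$ gives $M(Cy)\ge M(y)/C$ and
$L(Cy)\ge L(y)/C$.

If $\lfloor\psi(M)/\ell_\la\rfloor\ne0$, then $m(\la)\le M$ and this integer is at
most $M/m(\la)$. So Lemma~\ref{lemFarey} gives, for any set~$S$ of rationals in an
interval~$I$,
\begin{equation}\label{eqcount}
\sum_{\la\in S}\bigl\lfloor\psi(M)/\ell_\la\bigr\rfloor\le2M^2|I|
\quad\text{unless exactly one term is non-zero.}
\end{equation}

\medskip\noindent{\bf (a)} \emph{We first show that, for small~$z$,}
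\begin{equation}\label{eqcone}
\IM z\ge|z|/12\quad\Rightarrow\quad|f(z)|\le\ee^{-cL(|z|)}.
\end{equation}
Let $r=240|z|$. Take a disc $D_0$ based on~$A$ with ends in $[-r,-r/2]$ and
$[r/2,r]$, and let $\la$ range over the labels of its gaps. With a constant $C_0$
fixed below, set
\[ M=M(C_0r),\quad N=\lfloor\psi(M)\rfloor,\quad
p_\la=\Bigl\lfloor\frac{4N\log(4r/d_\la)}{\ell_\la}\Bigr\rfloor,\quad
P=\sum p_\la. \]

We claim that $P\le N$. Consider the shells
$S_j=\{\la\mid2^{-j-1}r<d_\la\le2^{-j}r\}$, $j\ge0$, and put $M_j=16(j+3)^2M$.
Since $\psi(M_j)\ge4(j+3)N$, we have $p_\la\le\lfloor\psi(M_j)/\ell_\la\rfloor$
on~$S_j$. By \eqref{eqcount}, the shells with at least two non-zero $p_\la$
contribute at most
\[ \sum_j4M_j^2\,2^{-j}r=C_1M^2r=(C_1/C_0)\,\psi(M), \]
with $C_1$ absolute. This is $\le N/2$ for $C_0=4C_1$. Each other shell has at
most one non-zero term. If it comes from a non-convergent, then
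$m(\la)^2\ge2^{j-1}/r$, so $\ell_\la\ge c(2^j/r)^{1/4}$. Hence these shells
contribute at most
\[ CN\Bigl(\sum_j(j+3)(2^{-j}r)^{1/4}
+\sum_{d_{\la_k}\le r}\frac{\log m_{k+1}}{\ell_{\la_k}}\Bigr)=o(N)
\qquad(r\to0), \]
which proves the claim.

Now let $G(\ze)=(r/\ze)^N\prod(1-z_\la/\ze)^{p_\la}$, a polynomial in $1/\ze$.
The function $\ze\mapsto(G(\ze)-G(z))/(\ze-z)$ is a linear combination of the
$\ze^{-n-1}$, $n\ge0$. As all the $a_n$ vanish, \eqref{eqCauchy} yields
\[ f(z)G(z)=\frac1{2\pi\I}\int_{\Ga_{D_0}}\frac{f(\ze)G(\ze)}{\ze-z}\,\dd\ze. \]
On $\pa D_0$ we have $|G|\le2^N3^P\le6^N$. On the square labelled~$\la$, each
linear factor of~$G$ has modulus at most $4r/d_\la$, and
$|1-z_\la/\ze|\le4\rho_\la/d_\la\le\rho_\la^{1/2}$. There, by the choice
of~$p_\la$,
\[ |G|\le(4r/d_\la)^{2N}\rho_\la^{p_\la/2}\le\rho_\la^{-1/2}. \]
Since $\dist(z,\Ga_{D_0})\ge cr$, \eqref{eqsmall} gives $|f(z)G(z)|\le C6^N$. On
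the other hand $|1-z_\la/z|\ge1/12$, so $|G(z)|\ge20^N$. Thus $|f(z)|\le
C\ee^{-N}$, and \eqref{eqcone} follows.

\medskip\noindent{\bf (b)} \emph{Propagation of smallness towards the real axis.}
Since $\rho_\la=O(d_\la^2)$, we can fix $\ka\ge2$ so large that the disc
$U=\{\IM z>\ka|z|^2\}$ lies in the domain of~$f$. Its boundary is parametrized by
$z(s)=s/(1-\I\ka s)$. Assume that $f\not\equiv0$ on~$U$. Then $\log|f|$ is
integrable on~$\pa U$, so
\[ h(s)=-\log|f(z(s))|\ge0,\qquad \eta(x)=\int_0^xh(s)\,\dd s \]
satisfy $\eta(x)\to0$ as $x\to0$. The Poisson kernel of~$U$ is
$(\IM z-\ka|z|^2)/(\pi|\ze-z|^2)$. Hence, for small~$x$,
\begin{equation}\label{eqPoisson}
-\log|f(z)|\ge c\,(\IM z-\ka|z|^2)\,\frac{\eta(x)}{x^2},\qquad z\in U,\ |z|\le3x.
\end{equation}

We claim that there are $c_1,c_2,L_0>0$ such that, for small~$x$,
$x^{3/2}\le y\le x$ and $L_0\le L\le c_1L(y)$,
\begin{equation}\label{eqprop}
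|f|\le\ee^{-L}\text{ on }\{|z|\le3x,\ \IM z\ge y/4\}
\ \Rightarrow\ \eta(2x)-\eta(x)\ge c_2xL.
\end{equation}
As $[x,2x]$ contains at least $x/y$ non-overlapping intervals of length $y/2$, it
suffices to show that $h$ has mean value $\ge cL$ on $[\xi-y/4,\xi+y/4]$ for each
$\xi\in[x,2x]$.

Take $D_1$ based on~$A$ with ends in $[\xi-2y,\xi-y]$ and $[\xi+y,\xi+2y]$. For the
labels~$\la$ of its gaps, put
\[ p_\la=\lfloor2L/\ell_\la\rfloor,\qquad P=\sum p_\la,\qquad
Q(z)=\prod\Bigl(\frac{z-z_\la}{4y}\Bigr)^{p_\la}. \]
Let $c_1\le1/2$ and define $M$ by $\psi(M)=2L$. Then $\psi(M)\le2c_1L(y)\le
L(y/(2c_1))$, so $yM^2\le4c_1L$. By \eqref{eqcount},
\begin{equation}\label{eqP}
P\le8M^2y+2L/\min\ell_\la\le(32c_1+o(1))L\qquad(x\to0).
\end{equation}
We have $|Q|\le1$ on~$\ov D_1$, and
$|Q|\le\rho_\la^{p_\la/2}\le\ee^{-L}\rho_\la^{-1/2}$ on the square
labelled~$\la$. Let
\[ \Phi(z)=\frac1{2\pi\I}\int_{\pa D_1}\frac{f(\ze)Q(\ze)}{\ze-z}\,\dd\ze. \]
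This function is holomorphic in~$D_1$, and $|\Phi|\le16$ for $|z-\xi|\le7y/8$. By
\eqref{eqCauchy} and \eqref{eqsmall},
\[ |fQ-\Phi|\le\ee^{-L}\qquad\text{on } D_1\cap\{\IM z\ge x^2/2\}. \]
In particular $|\Phi|\le2\ee^{-L}$ on the disc of centre $\xi+\I y/2$ and radius
$y/4$. The two-constants theorem gives $|\Phi|\le16\,\ee^{-\vartheta L}$ for
$|z-\xi|\le y/2$, with an absolute $\vartheta\in(0,1)$.

If $|s-\xi|\le y/4$, then $|z(s)-\xi|\le y/2$ and $\IM z(s)\ge x^2/2$. Hence
\[ h(s)\ge\vartheta L-\log17+\log|Q(z(s))|. \]
Now $|z(s)-z_\la|\ge|\RE z(s)-z_\la|$, and the derivative of $\RE z(s)$ lies in
$[1/2,1]$. So the mean value of $\log|Q(z(s))|$ is at least $-CP$, with $C$
absolute. By \eqref{eqP}, the mean value of~$h$ is at least $\vartheta L/2$ if
$c_1$ is small and $L_0$ large. This proves \eqref{eqprop}.

\medskip\noindent{\bf (c)} \emph{Conclusion.}
By \eqref{eqcone}, we may apply \eqref{eqprop} with $y=x$ and $L=cL(x)$. Replacing
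$x$ by $x/2$, we get $\eta(x)\ge cxL(x)=cx^2M(x)^2$. Thus, for some
$c_3\in(0,1)$ and all small~$x$,
\[ \mu:=\sqrt{\eta(x)}/x\qquad\text{satisfies}\qquad c_3M(x)\le\mu\le1/x. \]
Now take $y=c_3^2\psi(\mu)/\mu^2$. The lower bound on~$\mu$ gives $y\le x$. Also
$y\ge c\mu^{-3/2}=cx^{3/2}\eta(x)^{-3/4}\ge x^{3/2}$ for small~$x$, and
$L(y)\ge\psi(\mu)$. On the region in \eqref{eqprop} we have $\ka|z|^2\le y/8$, so
\eqref{eqPoisson} gives $-\log|f|\ge cy\mu^2=cc_3^2\psi(\mu)$. Therefore
\eqref{eqprop} applies with $L$ a fixed multiple of $\psi(\mu)$.

Put $e(x)=x\psi(1/x)$. Since $\psi(t)/t$ is non-increasing, we obtain
\begin{gather*}
\eta(2x)-\eta(x)\ge cx\psi(\mu)\ge c\sqrt{\eta(x)}\,e(x),\\
\sqrt{\eta(x)}\ge c_3xM(x)=c_3\,\psi(M(x))/M(x)\ge c_3e(x).
\end{gather*}
Together these give
\[ \sqrt{\eta(2x)}-\sqrt{\eta(x)}\ge c\,e(x). \]
Summing over $x=2^{-j}$ shows that $\sum2^{-j}\psi(2^j)<\infty$, contrary to the
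hypothesis. So $f$ vanishes on~$U$, hence on the upper half of its domain. The same
argument for $\ov{f(\bar z)}$ treats the lower half. \qed

\section{Proof of Proposition~\ref{propF}}

For $\La=\Exp(\la)$, let $w(\La)=\cot\pi(\la-\al_0)=\I+2\I q_0/(\La-q_0)$.
Condition \eqref{eqmom} is equivalent to $\sum c_\La w(\La)^n=0$ for all $n\ge0$.

\begin{lemma}\label{lemLag}
Let $Z\subset\R\setminus[-1,1]$ be infinite, with $Z_T=Z\cap(-T,T)$ finite for
all~$T$, and let $\Pi_T(w)=\prod_{x\in Z_T}(1-w/x)$. Suppose that
$|\Pi_T'(x)|^{-1}\le b(x)$ for $x\in Z_T$ along a sequence $T\to\infty$, where
$\sum b(x)|x|^n<\infty$ for all~$n$. Then there are $c(x)$, not all zero, with
$|c|\le b$ and $\sum c(x)x^n=0$ for all $n\ge0$.
\end{lemma}

\begin{proof}
By residues, $\sum_{Z_T}x^n/\Pi_T'(x)$ equals $0$ for $0\le n\le\#Z_T-2$, and
equals $-1$ for $n=-1$. Extract a pointwise limit of $1/\Pi'_T$ and use dominated
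convergence.
\end{proof}

Fix $\sigma\ge2$ with $d_\la\ge c\,m(\la)^{-\sigma}$, and an integer $p>2\sigma$.
Put
\[ \ph(t)=\frac{\psi(\sqrt t)}{\sqrt t}+\frac1{(1+\log t)^2},\qquad
\Theta(t)=384\int_{\max(t,1)}^\infty\ph(s)\,\frac{\dd s}s<\infty. \]
Both functions are non-increasing. For large~$t$ we have $\ph(2t)\ge\ph(t)/2$,
hence $\Theta(2t)\ge\Theta(t)/2$, and also $\Theta(t)\ge1/\log t$. We shall choose
$Z$ with density about $\Theta(|t|)^2$. Let
\[ t_i=i^p,\quad I_i=[t_i,t_{i+1}),\quad
N_i=\Bigl\lfloor\int_{I_i}\Theta^2\Bigr\rfloor,\quad M_i=32\,t_i\Theta(t_i). \]

\medskip\noindent{\bf (a)} \emph{For large $i$, each of $I_i$ and $-I_i$ contains
at least $N_i$ points $w(\La)$ with $m(\La)\le M_i$.}
Write $t=t_i$ and $M=M_i$. The corresponding interval~$I'$ of values of~$\la$ lies
within $1/t$ of~$\al_0$, and $|I'|\ge|I_i|/(4t^2)$. Thus
$M|I'|\ge t^{-1/p}/\log t$.

By Dirichlet's theorem, the middle half of~$I'$ is covered by intervals of radius
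$1/(mM)$ centred at rationals of denominator $m\le M$. These centres are within
$t^{-1/2}$ of~$\al_0$, so $m\ge ct^{1/(2\sigma)}$. The radii are therefore
$o(|I'|)$, and the centres lie in~$I'$. The intervals with $m\le M/32$ have total
length at most $|I'|/8$, by Lemma~\ref{lemFarey} or because there is at most one.
Each other interval has length at most $64/M^2$. So there are at least
$M^2|I'|/256\ge\Theta(t)^2|I_i|\ge N_i$ of them.

For all $i$ beyond a large $i_0$, we choose $N_i$ such points in~$I_i$ and $N_i$
in~$-I_i$. They form the set~$Z$. Below, $T$ is one of the~$t_i$.

\medskip\noindent{\bf (b)} \emph{With $\be=1-1/p$, uniformly in $T$ and $x\in Z_T$,}
\begin{equation}\label{eqpot}
\log|\Pi_T'(x)|=U_T(x)+O(|x|^\be\log|x|),\quad
U_T(x)=\int_{-T}^T\log\Bigl|1-\frac xt\Bigr|\,\Theta(|t|)^2\,\dd t.
\end{equation}
Say $x>0$. The left side is $-\log x+\sum_{x'\in Z_T\setminus\{x\}}\log|1-x/x'|$.
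There are $O(x^\be)$ points $x'$ in $[x-1,x+1]$. They come from rationals with
denominators $O(x)$, so $|x'-x|\ge cx^{-2}$. This interval thus contributes
$O(x^\be\log x)$ to both the sum and the integral.

The number of points of~$Z_T$ between $0$ and~$t$ differs from the corresponding
mass of $\mathbf 1_{(-T,T)}\Theta^2$ by $O(\min(|t|,|t|^\be))$. Integrating by parts
outside $[x-1,x+1]$ leaves boundary terms $O(x^\be\log x)$ and an error
\[ O\Bigl(\int_{|t-x|>1}\min(|t|,|t|^\be)\,\frac{x\,\dd t}{|t|\,|t-x|}\Bigr)
=O(x^\be\log x). \]

\medskip\noindent{\bf (c)} \emph{Lower bound for $U_T$.} The function
\[ k(u)=\int_0^u\log|1-v^{-2}|\,\dd v=(u+1)\log(u+1)+(u-1)\log|u-1|-2u\log u \]
increases on $(0,1/\sqrt2)$ and then decreases to~$0$. So $k\ge0$, and
$k\ge k(2)>1/2$ on $[1,2]$. Write $\Theta(t)^2\mathbf 1_{t<T}=\nu((t,\infty))$ with
$\nu$ a positive measure. For $1\le x<T$,
\[ U_T(\pm x)=x\int k(s/x)\,\dd\nu(s)\ge\frac x2\bigl(\Theta(x)^2-\Theta(2x)^2\bigr)
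\ge128\,x\,\Theta(x)\ph(2x), \]
because $\Theta(x)-\Theta(2x)\ge384\,\ph(2x)\log2$. In particular
$U_T(\pm x)\ge x/(\log x)^3$ for large~$x$, which dominates the error in
\eqref{eqpot}.

If $\pm x=w(\La)\in Z$, then $m(\La)\le M':=64x\Theta(x)$. As $M'\ge\sqrt{2x}$, we
have $\psi(M')\le M'\ph(2x)$. Hence $U_T(\pm x)\ge2\psi(m(\La))$, and
\eqref{eqpot} gives
\[ |\Pi_T'(w(\La))|^{-1}\le C\ee^{-\psi(m(\La))}. \]
Since $|w(\La)|\le Cm(\La)^\sigma$, Lemma~\ref{lemLag} concludes the proof. \qed

\bigskip
\begin{center}{\Large\bf Part B: Applications to small divisor problems}\end{center}

\section{Quasianalyticity of the solutions}

The first three problems below are those of \cite{MS2}. The fourth describes the
invariant curves of standard maps \cite{CMS}.
\begin{align*}
\tn L&\qquad h(qz)-qh(z)=qg(z),\\
\tn S&\qquad h(qz)=q\bigl(h(z)+g(h(z))\bigr),\\
\tn C&\qquad u(\th+\al)-u(\th)+\be=\eps g(\th+u(\th)),\\
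\tn T&\qquad u(\th+\al)-2u(\th)+u(\th-\al)=\eps g(\th+u(\th)).
\end{align*}
In \tn L and \tn S, $g\in z^2\C\{z\}$ is given and $h=z+O(z^2)$ is unknown. In
\tn C and \tn T, $g$ is $1$-periodic, of zero mean and holomorphic for
$|\IM\th|<R$. The unknowns are a periodic~$u$ of zero mean and, in \tn C, a
number~$\be$.

For irrational $\al$, put $t_k(\al)=\log m_{k+1}(\al)/m_k(\al)$ and
$\gB(\al)=\sum_k\log a_{k+1}(\al)/m_k(\al)$. Then $\gB\le\sum t_k\le\gB+C$, and
$\al$ is a \emph{Bruno number} if these sums are finite. Fix $\tau\in(0,1)$. The
closed sets used in \cite{MS2} are
\begin{gather*}
A_M^{\tn L}=\{\sup_kt_k\le M\}\quad(M>\log3),\qquad
A_M^{\tn S}=\{\gB\le M\}\quad(M>0),\\
A_M^{\tn C}=\{\al\mid\forall\la\in\Q,\ |\al-\la|\ge M^{-1}m(\la)^{-2-\tau}\}
\quad(M>2\ze(1+\tau)).
\end{gather*}
For $\mathrm a=\mathrm L,\mathrm S,\mathrm C$, let $K_M^{\tn a}=K(A_M^{\tn a})$.
Given Banach spaces~$B_M$, increasing with continuous injections, let $\gO^{\tn a}$
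be the space of functions on $\bigcup_MK_M^{\tn a}$ which lie in
$\gO(K_M^{\tn a},B_M)$ for every~$M$. The monogenic space
$\gM^{\tn a}\subset\gO^{\tn a}$ is defined likewise with $\Chol$. By
\cite[Theorem~B]{MS2}, the solution of Problem~\tn a belongs to $\gM^{\tn a}$ for
suitable spaces~$B_M$ of bounded holomorphic functions.

\begin{thmB}
\begin{enumerate}[(i)]
\item Let $\al_0$ be a Bruno number. Then $\gO(K_M^{\tn L},B)$ is quasianalytic
at~$q_0$ if $\al_0\in A_M^{\tn L}$, and so is $\gO(K_M^{\tn S},B)$ if
$\gB(\al_0)<M$. Hence $\gO^{\tn L}$ and $\gO^{\tn S}$ are quasianalytic at~$q_0$.
For their elements, the expansion holds along every $K_M^{\tn a}$
containing~$q_0$, in the norm of some $B_{M'}$.
\item $\gO^{\tn S}$ is quasianalytic at every point of $\bigcup K_M^{\tn S}$. A
non-zero element has finitely many zeros in each $K_M^{\tn S}$, hence at most
countably many in all.
\item Let $B_M=\C$. If $\al_0\in\bigcup A_M^{\tn L}$ and $j\,t_{k_j}(\al_0)\to\infty$
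for some increasing sequence $(k_j)$, then $\gM^{\tn L}$ is not quasianalytic
at~$q_0$. If $\al_0\in\bigcup A_M^{\tn C}$, then $\gM^{\tn C}$ is not
quasianalytic at~$q_0$.
\end{enumerate}
\end{thmB}

The last assertion, which is close to an example of \cite{GS}, concerns the space
and not the solution. Let $\mathcal B_r$ be the Banach space of bounded holomorphic
maps from $\{|\eps|<r\}$ to $\C\times\gO(\{|\IM\th|\le R/2\}/\Z,\C)$, and set
$\be=0$ in Problem~\tn T.

\begin{thmC}
Consider Problem \tn C or \tn T, a Bruno number $\al_0$, and $M>2\ze(1+\tau)$.
There are $r>0$ and a closed $\Z$-invariant set $A\supset A_M^{\tn C}\cup\{\al_0\}$
such that:
\begin{enumerate}[(i)]
\item the solution $(\be,u)$ which is holomorphic in $\eps$ and vanishes at
$\eps=0$ belongs to $\gO(K(A),\mathcal B_r)$;
\item for every $B$, the space $\gO(K(A),B)$ is quasianalytic at~$q_0$ and at each
point of $K_M^{\tn C}\cap\SS$, and at the latter points the expansions hold
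along~$K_M^{\tn C}$;
\item a non-zero element of $\gO(K(A),B)$ has finitely many zeros in $K_M^{\tn C}$.
\end{enumerate}
\end{thmC}

The full conjugacy at one multiplier already determines~$g$. The interest of these
statements is that they apply to each scalar quantity separately, for instance
$h(q,z)$ or $\be(q,\eps)$ with $z$ or~$\eps$ fixed. Here is an example.

\begin{corC}
Let $V_1,V_2$ be real analytic and $1$-periodic, and let $b_i$ be Mather's minimal
action for the generating function $\frac12(\th'-\th)^2+\eps V_i(\th)$. Suppose that
the real number $\eps$ is small enough, depending on $V_1,V_2,\tau,M$. If
$b_1(\al)-b_2(\al)=O(|\al-\al'|^N)$ for all~$N$ along some sequence in
$A_M^{\tn C}\setminus\{\al'\}$ tending to~$\al'$, then $b_1=b_2$ on~$A_M^{\tn C}$.
\end{corC}

\begin{rem}
Theorem~B(iii) applies when $\limsup t_k>0$, and also when $t_k\sim(\log k)/k$. So
the Bruno condition in (i) cannot be weakened much. We do not decide the points of
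Problem~\tn L which satisfy neither hypothesis. Nor do we prove the necessity of
(i) in Theorem~A at non-Diophantine points.
\end{rem}

\section{Proof of Theorems B and C}

The weight $\psi_0(t)=t/(2+\log t)$ satisfies $\sum\psi_0(m)/m^2=\infty$. The link
with Part~A is the following lemma, proved in Appendix~\ref{appBruno}.

\begin{lemma}\label{lemBruno}
Let $\al_0$ be a Bruno number and $\ga>0$ small enough. There is a $\Z$-periodic
family $\rho_\la\le\ga\,\ee^{-\psi_0(m(\la))}$, adapted to $(\psi_0,\al_0)$, with the
following property. Call an index~$i$ \emph{tame} for an irrational~$x$ if
$\log m_{i+1}(x)\le2\ell_{\la_i(x)}$. Then
\[ \omega(N)=\sup_x\sum_{i\ \mathrm{tame},\ m_i(x)\ge N}t_i(x) \]
is finite for $N\ge1$ and tends to~$0$ as $N\to\infty$.
\end{lemma}

We fix such a family and put $A=A(\rho)$. For $x\in A$ all indices are tame,
because $\rho_{\la_i(x)}\le|x-\la_i(x)|<1/m_{i+1}(x)$. So $\sum t_i$ converges
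uniformly on~$A$.

\subsection{Case of the cohomological equation and of the Siegel problem}

\emph{Proof of Theorem~B(i).} The terms of $\sum t_i$ and of $\gB$ are locally
constant on the irrationals, and both series converge uniformly on~$A$. So, under
the stated hypothesis, $A\cap[a,b]\subset A_M^{\tn a}$ for some $a<\al_0<b$ in~$A$.
The disc~$D$ of diameter $(a,b)$ satisfies $\ov D\cap A^\C\subset(A_M^{\tn a})^\C$.
Lemma~\ref{lemExp}, Proposition~\ref{propU} and analytic continuation give the
quasianalyticity.

Now let $f\in\gO^{\tn a}$, let $\al\in(A_M^{\tn a})^\C$ be close to~$\al_0$, and let
$\al_*\in A_M^{\tn a}$ be as in \eqref{eqstar}. The radii
\[ \rho'_\la=\rho_\la\min(1,|\al_*-\la|) \]
form an adapted family, and $\rho'_\la\le2\rho_\la|\al-\la|\le|\al-\la|/4$. Let
$x\in A(\rho')$ and $\la=\la_i(x)$. If $i$ is not tame, then
$\log m_{i+1}(x)\le2\log^+(1/|\al_*-\la|)$. By \eqref{eqCF} this gives
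\[ t_i(x)\le\frac{2\log(2m_i(x)^2)}{m_i(x)}+2t_k(\al_*), \]
where the last term is present only if $\la=\la_k(\al_*)$. The tame indices
contribute at most $\omega(1)$ in all. Hence $A(\rho')\subset A_{M'}^{\tn a}$, with
$M'$ independent of~$\al$.

Apply Lemma~\ref{lemExp} to~$\rho'$, with the disc of diameter
$(\al_0-1,\al_0+1)$ and the norm of~$B_{M'}$. The sum in its bound is at most
$2\sum\rho_\la d_\la^{-N}$. So the remainder is $O(|\al-\al_0|^N)$, uniformly
in~$\al$.

\medskip\noindent\emph{Proof of Theorem~B(ii).} Points of the domain on~$\SS$ are
Bruno points, covered by~(i). A point off~$\SS$ is interior to $K_M^{\tn S}$ for
large~$M$. If the Taylor series of~$f$ vanishes there, then $f$ vanishes on one
side of~$\SS$. Its expansion at a Bruno point is then zero, so $f\equiv0$. Finally,
infinitely many zeros in $K_M^{\tn S}$ accumulate at a point of $K_M^{\tn S}$. The
expansion there holds along $K_M^{\tn S}$, so its coefficients vanish one after
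the other.

\medskip\noindent\emph{Proof of Theorem~B(iii).} For $\gM^{\tn C}$, apply
Proposition~\ref{propF} to $\psi(t)=\sqrt t$. Since
$\dist(\La,K_M^{\tn C})\ge c\,m(\La)^{-2-\tau}$, Remark~\ref{remBWD} gives a non-zero
element of $\gM^{\tn C}$ which is flat at~$q_0$.

For $\gM^{\tn L}$, let $\La_j=\Exp(\la_{k_j})$ and $x_j=w(\La_j)$. For large~$j$,
\eqref{eqCF} gives $m_{k_j+1}\le|x_j|\le m_{k_j+1}^2$, and therefore
\[ \log|x_j|\ge t_{k_j}m_{k_j},\qquad \log|x_{j+1}|\ge m_{k_j+1}/j. \]
As $m_{k_j+1}$ grows at least geometrically, we may discard finitely many terms
and assume $|x_1|\ge2$ and $|x_{j+1}|\ge4|x_j|^2$. For $Z=\{x_j\}$ we then have
$|1-x_j/x_i|\ge|x_j|^{1/2}$ when $i<j$, so $|\Pi_T'(x_j)|\ge c|x_j|^{(j-3)/2}$.

Lemma~\ref{lemLag} gives coefficients $c_{\La_j}=O(|x_j|^{-(j-3)/2})$, not all zero,
which satisfy \eqref{eqmom}. Since $j\,t_{k_j}\to\infty$, we have
$c_{\La_j}|x_j|^N=O(\ee^{-M'm_{k_j}})$ for all $N,M'$. By \eqref{eqstar} and
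\eqref{eqCF}, $\dist(\La,K_M^{\tn L})\ge c\,\ee^{-Mm(\La)}/m(\La)$.
Remark~\ref{remBWD} again gives a non-zero flat function. \qed

\subsection{Case of circle maps and standard maps}\label{secKAM}

\emph{Proof of Theorem~C(ii) and (iii).} Take $\ga$ in Lemma~\ref{lemBruno} so small
that $8\rho_\la^{1/2}\le M^{-1}m(\la)^{-2-\tau}$ for all~$\la$. By \eqref{eqstar},
$|\al-\la|\ge4\rho_\la^{1/2}$ on $(A_M^{\tn C})^\C$. Thus $A\supset A_M^{\tn C}$, and
$\rho$ is also adapted to $(\psi_0,\al')$ for every $\al'\in A_M^{\tn C}$.
Lemma~\ref{lemExp}, \eqref{eqsmall} and Proposition~\ref{propU} give~(ii). The
points of $K_M^{\tn C}\setminus\SS$ are interior to $K(A)$, so (iii) follows as in
Theorem~B(ii).

\medskip\noindent\emph{Proof of Theorem~C(i).} For $q=\Exp(\al)\in K(A)$, put
\[ \Om(N)=\max\Bigl(1,\max_{0<|k|\le N}|q^k-1|^{-1}\Bigr),\qquad X(N)=N\Om(N). \]
We have $|q^k-1|\ge c\min(1,\dist(k\al,\Z))\ge\frac c2\dist(k\al_*,\Z)$. So
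$\Om(N)\le Cm_{i+1}(\al_*)$ when $m_i(\al_*)\le N<m_{i+1}(\al_*)$. Separating the
indices with $m_i(\al_*)<N_1$ from the others, we get for every~$N_1$
\[ \sum_{j\ge j_0}2^{-j}\log\Om(2^j)\le
C2^{-j_0}+2^{1-j_0}N_1\omega(1)+2\omega(N_1). \]
Consequently
\begin{equation}\label{equnif}
\sum_{j\ge j_0}2^{-j}\log X(2^j)\to0\quad\text{as } j_0\to\infty,
\text{ uniformly in } q.
\end{equation}

For $v=\sum v_k\ee^{2\pi\I k\th}$ we use the algebra norms
$\norm v_s=\sum|v_k|\ee^{2\pi|k|s}$. They satisfy
$\norm{v'}_{s-\sigma}\le\norm v_s/\sigma$ and
$\norm{v\circ(\ID+u)}_s\le\norm v_{s+\norm u_s}$. The shifts
$v^\pm=v(\cdot\pm\al)$ have coefficients $q^{\pm k}v_k$. Let
$[v]_s=\norm v_s+\norm{v^+}_s$ in Problem~\tn C, and add $\norm{v^-}_s$ in
Problem~\tn T. Let $T_N$ be the truncation to $|k|\le N$, and $R_N=1-T_N$. Let $E_q$
divide $v_k$ by $q^k-1$ for $k\ne0$ and remove the mean value $\langle v\rangle$.
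Since $|q^k/(q^k-1)|=|q^{-k}-1|^{-1}$, both $E_qT_Nv$ and $(E_qT_Nv)^+$ have norm at
most $\Om(N)\norm v_s$.

\smallskip\noindent{\bf (a)} \emph{One Newton step.} Let $|\eps|\le1$,
$2R/3\le s-\sigma<s\le3R/4$ and $\sigma\ge1/N$. Suppose that $[u]_s+[u']_s$ is below
a small constant. Let $e$ be the left side minus the right side of the equation,
and suppose $\norm e_s\le E$ with $X^4E$ small, where $X=X(N)$. Put $h=\ID+u$ and
$a=1+u'$. We replace $u$ by $u+aw$ with $w=E_qT_Nv$, where $v$ has zero mean and is
chosen below. Write
\[ \mathcal R=g\circ(h+aw)-g\circ h-(g'\circ h)\,aw. \]

In Problem~\tn C, we also replace $\be$ by $\be+\be_1$, and take
\[ \be_1=-\langle e/a^+\rangle/\langle1/a^+\rangle,\qquad v=-(e+\be_1)/a^+. \]
Since $e'=a^+-a-\eps(g'\circ h)a$, the new error is
\[ \tilde e=-a^+R_Nv+e'w-\eps\mathcal R. \]

In Problem~\tn T we have $\langle ae\rangle=0$. Indeed $\langle a\,g\circ h\rangle=0$,
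and the terms $\pm k$ cancel in $\langle u'(u^+-2u+u^-)\rangle$. Let $\chi$ be the
zero-mean solution of $\chi-\chi^-=-T_N(ae)$. Let $b=aa^+$ and $v=(\chi+c_0)/b$,
with the constant $c_0$ such that $\langle v\rangle=0$. Then
$\norm v_s+\norm{v^-}_s\le C\Om(N)E$. Since $e'=a^+-2a+a^--\eps(g'\circ h)a$,
\begin{align*}
a\tilde e&=ae+b(w^+-w)-b^-(w-w^-)+awe'-\eps a\mathcal R\\
&=R_N(ae)-bR_Nv+b^-R_Nv^-+awe'-\eps a\mathcal R.
\end{align*}

In both cases $[w]_s\le C\Om(N)^2E$ and $\norm{\mathcal R}_s\le C\norm w_s^2$, so
\[ |\be_1|+[aw]_{s-\sigma}+[(aw)']_{s-\sigma}\le CX^2E,\qquad
\norm{\tilde e}_{s-\sigma}\le CX^4\bigl(E\ee^{-2\pi N\sigma}+E^2\bigr). \]

\smallskip\noindent{\bf (b)} \emph{Iteration.} Let $E_n=E_0^{(3/2)^n}$ with $E_0$
small. Let $N_n$ be the largest power of~$2$ with $X(N_n)\le E_n^{-1/10}$, and let
$\sigma_n=\log(1/E_n)/N_n$. By \eqref{equnif}, $N_0\to\infty$ as $E_0\to0$,
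uniformly in~$q$. If $N_n=2^j$, then $\log(1/E_n)<10\log X(2^{j+1})$. Since
$\log(1/E_n)$ is a geometric sequence,
\[ \sum_n\sigma_n\le30\sum_{2^j\ge N_0}2^{-j}\log X(2^{j+1}). \]
This is less than $R/12$ for small $E_0$, uniformly in~$q$.

Start from $(\be,u)=(0,0)$ and $s=3R/4$, with $|\eps|<2r$ and
$2r\norm g_{3R/4}\le E_0$. Step~$n$ produces an error at most $CE_n^{8/5}\le E_{n+1}$
and a correction at most $CE_n^{4/5}$. So the iteration converges to a solution
which is uniformly small in $[\,\cdot\,]_{2R/3}$, holomorphic in~$\eps$, and zero at
$\eps=0$. Replacing $h$ by $h(\cdot-\langle u\rangle)$ makes $u$ of zero mean, with
$u$ and $u^+$ uniformly bounded for $|\IM\th|\le R/2$.

\smallskip\noindent{\bf (c)} \emph{Dependence on $q$.} Write $u=\sum\eps^nu_n$ and
$\be=\sum\eps^n\be_n$. The coefficient $v_n$ of $\eps^{n-1}$ in $g\circ(\ID+u)$ is a
polynomial in $u_1,\dots,u_{n-1}$ and the derivatives of~$g$. The equation
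determines $u_n$ and $u_n^+$ from $v_n$ by Fourier multipliers which are products of
at most two factors $\pm(q^{\pm k}-1)^{-1}$, and $\be_n=\langle v_n\rangle$ in
Problem~\tn C. These multipliers belong to $\gO(K(A),\C)$, with norms $\ee^{o(|k|)}$
by \eqref{equnif}. By induction, $\be_n$, $u_n$ and $u_n^+$ are continuous in
$q\in K(A)$ and holomorphic in its interior, on every strip $|\IM\th|\le s<R$.
Cauchy's inequalities in~$\eps$ and the bounds of~(b) show that the series converge
uniformly for $q\in K(A)$ and $|\eps|\le r$. This proves~(i), and the same
statement for~$u^+$. \qed

\medskip\noindent\emph{Proof of Corollary~C.} Apply Theorem~C to Problem~\tn T with
$g=V_i'$ and some $\al_0\in A_M^{\tn C}$; the set $A$ does not depend on~$g$. For
real $\al\in A$ and small real~$\eps$, the solution parametrizes an invariant graph.
Its orbits minimize the action, so (see \cite{CMSS})
\[ b_i(\al)=\tfrac12\al^2+
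\bigl\langle\tfrac12(u^+-u)^2+\eps V_i\circ(\ID+u)\bigr\rangle. \]
Thus $b_1-b_2$ extends to an element of $\gO(K(A),\C)$. Its expansion at
$\Exp(\al')$ holds along $K_M^{\tn C}$ and is zero by hypothesis, so it vanishes
identically. \qed

\appendix
\section{Appendix}

\subsection{Continued fractions}\label{appCF}

We use the following standard facts \cite{HW}. For an irrational~$\al$ with partial
quotients $a_k$ and convergents $\la_k=n_k/m_k$, one has
$m_{k+1}=a_{k+1}m_k+m_{k-1}$, hence $m_{k+2}\ge2m_k$. Moreover
\begin{equation}\label{eqCF}
\frac1{2m_km_{k+1}}<|\al-\la_k|<\frac1{m_km_{k+1}},\qquad
|\al-\la|\ge\frac1{2m(\la)^2}\ \text{ for all other }\la\in\Q,
\end{equation}
and $\dist(j\al,\Z)>1/(2m_{k+1})$ for $0<j<m_{k+1}$. A rational has exactly two
finite expansions, of the forms $[\dots,a]$ and $[\dots,a-1,1]$.

\subsection{Proof of Lemmas \ref{lemGap} and \ref{lemFarey}}\label{appLem}

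For small $\ga_0$ the removed intervals do not cover any unit interval, so each
gap~$J$ is bounded. Choose $\la\in J$ with $\rho=\rho_\la$ maximal. Since
$m^2\ee^{-\psi(m)}$ is bounded, $3m(\la)\le\rho^{-1/2}$ for small~$\ga_0$. Any
$\la'\ne\la$ with $|\la'-\la|\le3\rho$ therefore has $m(\la')\ge\rho^{-1/2}$. The
intervals about these $\la'$ have total length at most
\[ 4\ga_0\sum_{m\ge\rho^{-1/2}}m\,\ee^{-\psi(m)}\le C\ga_0\rho<\rho. \]
The intervals about the remaining rationals $\la'\ne\la$ of~$J$ do not meet
$[\la-2\rho,\la+2\rho]$. So $J$ contains neither $[\la+\rho,\la+2\rho]$ nor
$[\la-2\rho,\la-\rho]$. This proves Lemma~\ref{lemGap}.

Two distinct rationals with denominators $m,m'\le M$ are at distance at least
$1/(mm')\ge(1/m+1/m')/(2M)$. Summing over consecutive ones proves
Lemma~\ref{lemFarey}. \qed

\subsection{Proof of Lemma~\ref{lemBruno}}\label{appBruno}

Let $\de_k=(\sum_{i\ge k}t_i(\al_0))^{1/2}$. Then $\de_k\to0$,
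$t_k(\al_0)\le\de_k^2$ and $\sum t_k(\al_0)/\de_k<\infty$. Set
\[ \ell_\la=\log(1/\ga)+\psi_0(m(\la))+
\begin{cases}\de_km_k&\text{if }\la\equiv\la_k \bmod1,\ k\ge2,\\
0&\text{otherwise.}\end{cases} \]
For large $k$ we have $\log(1/d_{\la_k})\le3t_k(\al_0)m_k\le\de_km_k$. With
\eqref{eqCF}, this shows that $\rho$ is adapted for small~$\ga$.

We may take $x,\al_0\in(0,1)$. Write $\mu_i=m_i(x)$. A tame index satisfies
$t_i(x)\le C/(2+\log\mu_i)$, with an extra term $2\de_k$ if $\la_i(x)=\la_k$. These
bounds are uniform, so it suffices to treat large~$N$. Split the tame indices with
$\mu_i\ge N$ into three classes.

Those with $\log\mu_{i+1}\le\sqrt{\mu_i}$ contribute at most
$\sum\mu_i^{-1/2}\le CN^{-1/2}$.

Next consider those with $\log\mu_{i+1}>\sqrt{\mu_i}$ for which $\la_i(x)$ is not a
convergent of~$\al_0$. From one such index to the next, $\log\mu_i$ at least
doubles. They contribute at most $C/\log N$.

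For the remaining indices, $\la_i(x)$ is a convergent of~$\al_0$. Let $\nu\le\infty$
be the first index where the partial quotients of $x$ and~$\al_0$ differ. The
description of the two expansions of a rational shows that $i\le\nu+1$. For
$i\le\nu-2$ we have $\mu_i=m_i$ and $t_i(x)=t_i(\al_0)$. So this class contributes at
most
\[ \sum_{m_i\ge N}t_i(\al_0)+3\Bigl(\frac C{\log N}+2\max_{m_k\ge N}\de_k\Bigr). \]
All three bounds are independent of~$x$ and tend to~$0$ as $N\to\infty$. \qed

\end{document}
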